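\documentclass[a4paper,oneside]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\def\rr{{\mathbb R}}\def\zz{{\mathbb Z}}
\def\i{{\rm i}}\def\e{{\rm e}}\def\p{\partial}
\def\cA{{\mathcal A}}\def\cB{{\mathcal B}}\def\cD{{\mathcal D}}
\def\cG{{\mathcal G}}\def\cH{{\mathcal H}}\def\cK{{\mathcal K}}
\def\cP{{\mathcal P}}\def\cU{{\mathcal U}}
\def\cinf{C^\infty}\def\coinf{C_0^\infty}\def\one{{\bf 1}}
\newcommand{\wick}[1]{{:}#1{:}}
\DeclareMathOperator{\WF}{WF}
\DeclareMathOperator{\Dom}{Dom}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\title[Hadamard states for the $P(\varphi)_2$ model]{Hadamard states for the $P(\varphi)_2$ model\\ on globally hyperbolic spacetimes}
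\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the quantized Klein-Gordon field with a polynomial self-interaction on an arbitrary smooth globally hyperbolic spacetime of dimension two. Without using perturbation theory, we construct states whose correlation functions satisfy the microlocal spectrum condition of Brunetti, Fredenhagen and K\"ohler. No symmetry, analyticity or asymptotic condition is imposed on the metric, and the coupling need not be small. The states come from smooth solutions of the functional Schr\"odinger equation, which takes over the role of the Riccati equation in the pseudodifferential construction of Hadamard states for linear fields. Their wave front sets are controlled by an inequality which replaces Egorov's theorem. We also show that the resulting class of states does not depend on the Cauchy surface and the coordinates used to define it.
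\end{abstract}
\maketitle

\section{Introduction \& summary of results}

\subsection{Introduction}
On Minkowski space, the physical states of a quantum field are singled out by positivity of the energy. A general spacetime has no conserved energy. The accepted substitute is a restriction on the wave front sets of correlation functions, the \emph{microlocal spectrum condition} of Brunetti, Fredenhagen and K\"ohler \cite{BFK}. It was designed to apply to interacting fields, and a version of it is among the axioms of Hollands and Wald \cite{HW2}. To our knowledge, however, no interacting field has been shown to satisfy it non-perturbatively on a spacetime without symmetries. In this paper we prove it for the $P(\varphi)_2$ model on every globally hyperbolic spacetime of dimension two.

We first recall the objects involved.

\subsubsection{Nonlinear Klein-Gordon fields}\label{ss:fields}
Let $(M,g)$ be a spacetime of signature $(-,+)$, and let $V(z,\lambda)=\sum_{l=0}^pV_l(z)\lambda^l$ be a polynomial with coefficients depending on $z\in M$. The classical field equation is
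\[
-\nabla^a\nabla_a\varphi+\p_\lambda V(z,\varphi)=0.
\]
Its quantization involves hermitian operator-valued distributions $\varphi^l$, $0\le l\le p$, with a common invariant domain. Here $\varphi^0=\one$, $\varphi^1$ is the field, and the others are its Wick powers. They are required to satisfy
\begin{equation}\label{e:axioms}
\begin{array}{rl}
i)&[\varphi^l(f),\varphi^{l'}(f')]=0\ \hbox{ if }\supp f,\ \supp f'\hbox{ are causally disjoint},\\[2mm]
ii)&-\nabla^a\nabla_a\varphi^1+\sum_{l=1}^p lV_l\,\varphi^{l-1}=0.
\end{array}
\end{equation}
By a \emph{state} we mean the family of distributions
\[
\omega_{l_1\dots l_n}(f_1\otimes\dots\otimes f_n)=(\Psi|\varphi^{l_1}(f_1)\cdots\varphi^{l_n}(f_n)\Psi)
\]
given by such fields and a unit vector $\Psi$ in their domain. By Wightman's reconstruction theorem, states are characterized by positivity and by linear conditions, each of which involves finitely many test functions.

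\subsubsection{The microlocal spectrum condition}
We call a covector $k$ future directed if $g^{-1}k$ is. Given $z_1,\dots,z_n\in M$, an \emph{edge} $e$ consists of two indices $i(e)<j(e)$, a piecewise smooth curve from $z_{i(e)}$ to $z_{j(e)}$, and a parallel, future directed, causal covector field $k_e$ along this curve. Let $\Gamma_n$ be the set of $(z_1,k_1;\dots;z_n,k_n)\in T^*M^n\setminus 0$ such that, for some finite family of edges,
\[
k_i=\sum_{i(e)=i}k_e(z_i)-\sum_{j(e)=i}k_e(z_i),\quad 1\le i\le n.
\]
The condition introduced in \cite{BFK} reads
\begin{equation}\label{e:musc}\tag{$\mu$SC}
\WF(\omega_{l_1\dots l_n})\subset\Gamma_n\ \hbox{ for all }n\hbox{ and }l_1,\dots,l_n.
\end{equation}

\subsubsection{Hadamard states}
For linear fields, \eqref{e:musc} grew out of Radzikowski's characterization of \emph{Hadamard states} \cite{Ra}. It holds for Wick powers of free fields in quasi-free Hadamard states \cite{BFK}; see \cite{Sa} for other states and for generalized free fields. Hadamard states were obtained by a deformation argument in \cite{FNW}, and by pseudodifferential calculus by Junker \cite{Ju}, G\'erard and Wrochna \cite{GW}, and G\'erard, Oulghazi and Wrochna \cite{GOW}. Recent results cover timelike boundaries \cite{CS} and linearized gravity on asymptotically flat spacetimes \cite{GMW}. All these constructions reduce to a problem about a two-point function which solves a linear equation.

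Much less is known for interacting fields. On Minkowski space, \eqref{e:musc} follows from the Wightman axioms \cite{BFK}. On general spacetimes, interacting fields have been constructed as formal power series \cite{BF,HW1}. The $P(\varphi)_2$ model of Glimm and Jaffe \cite{GJ} has been extended to de Sitter space \cite{FHN,BJM} and, with a space cutoff, to static metrics \cite{GP}. In these works the states are selected by means of isometries. The closest predecessor of the present paper is Dimock's study of $P(\varphi)_2$ models with variable coefficients \cite{Di}, which predates \eqref{e:musc}. We claim no novelty for the existence of the dynamics. Our concern is with states and their singularities.

\subsection{Content of the paper}
We work under the following assumption.

\begin{hypothesis}\label{hyp}
$(M,g)$ is a smooth, connected, oriented, globally hyperbolic spacetime of dimension two. The degree $p\ge4$ is even, the coefficients $V_l$ are real and smooth, and $V_p$ is a positive constant.
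\end{hypothesis}

This includes the $\varphi^4$ model with any mass, any coupling to the curvature and any positive coupling constant. The Cauchy surfaces may be compact or not.

In Sect. \ref{sec:geo} we recall that $M$ has global conformal charts, in which $g=\Omega^2(-dt^2+dx^2)$, and we describe $\Gamma_n$ in these charts. In a chart, the model is the canonical theory with formal Hamiltonian
\begin{equation}\label{e:formal}
H(t)=\int\Big(\tfrac12\pi^2+\tfrac12(\p_x\phi)^2+\Omega^2V(t,x,\phi)\Big)dx,
\end{equation}
where $V$ is Wick ordered with respect to $-\frac1{2\pi}\log$ of the geodesic distance.

Sect. \ref{sec:abs} contains the main analytic result, Thm. \ref{th:egorov}. It concerns an abstract Schr\"odinger equation whose generator is a semibounded form depending smoothly on time, and it bounds the time frequencies of solutions up to rapidly decreasing errors.

In Sect. \ref{sec:model} we apply it to a model version of \eqref{e:formal} with uniformly controlled coefficients. We introduce \emph{Hadamard vectors}, the initial data of smooth solutions of the Schr\"odinger equation. We show that they form a dense invariant domain for the fields, which is covariant under conformal changes of coordinates, and we estimate the wave front sets of their correlation functions.

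In Sect. \ref{sec:had} we return to $M$. We call a family $\omega_{l_1\dots l_n}$ a \emph{Hadamard state} if, on each relatively compact region, it is given by a Hadamard vector of a model Hamiltonian whose density agrees there with that of \eqref{e:formal} (see Def. \ref{def:had}). Our results are summarized as follows.

\begin{theorem}\label{th:main}
Assume Hypothesis \ref{hyp}. Then the set of Hadamard states is not empty, and it does not depend on the conformal chart. Every Hadamard state $\omega$ has the following properties:
\begin{enumerate}
\item it is a state in the sense of \ref{ss:fields};
\item it satisfies the microlocal spectrum condition \eqref{e:musc};
\item if $(z,k_1;\dots;z,k_n)\in\WF(\omega_{l_1\dots l_n})$, then $k_1+\dots+k_n=0$ and each partial sum $k_1+\dots+k_j$ lies in the closed future cone;
\item $\omega_{l_1\dots l_n}$ is smooth near any $n$-tuple of pairwise causally disjoint points.
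\end{enumerate}
\end{theorem}

The set $\Gamma_n$ is large when $g$ is not flat. What we actually prove is that the wave front set lies in an explicit closed cone, see Thm. \ref{th:wf}. There are also stronger variants of \eqref{e:musc}, in which the curves must be causal or null geodesics \cite{BF,Sa}. We do not prove those.

\subsection{From the Riccati equation to the Schr\"odinger equation}
Our strategy has a linear analogue in \cite{GOW}. There, a conformal transformation reduces the Klein-Gordon operator to a model operator, in the simplest case $\p_t^2+a(t)$. This operator is factorized by solving, to all orders, the Riccati equation
\begin{equation}\label{e:ric}
\i\p_tb-b^2+a=0.
\end{equation}
One is left with first order evolutions whose generators have a sign and act on a fixed scale of spaces. The Hadamard property then follows from Egorov's theorem.

The link with the nonlinear problem is a formal computation. Up to a time-dependent factor, the Gaussian $\exp(-\frac12\phi\cdot b(t)\phi)$ solves the Schr\"odinger equation of $\frac12(\pi\cdot\pi+\phi\cdot a(t)\phi)$ exactly when $b$ solves \eqref{e:ric}. With an interaction there are no Gaussian solutions, but $\p_t+\i H(t)$ is still a first order operator with a semibounded generator, and the form domain of $H(t)$ is fixed. If $u$ is a smooth solution with values in this domain, then all the vectors
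\[
\Psi_0=u(0),\qquad\Psi_{k+1}=-\i\sum_{j=0}^k\binom kjH^{(j)}(0)\Psi_{k-j}
\]
belong to it. Like the symbolic solution of \eqref{e:ric}, these conditions involve the full Taylor series of the metric at the Cauchy surface.

There is no longer a Hamiltonian flow along which to transport singularities. Egorov's theorem is therefore replaced by an inequality, and we recover the light cone by applying this inequality in all uniformly moving frames.

\subsection{Notation}
- scalar products and dualities $(\cdot|\cdot)$ are antilinear in the first argument.

- inequalities between operators are meant as inequalities between forms.

- a dot stands for $\p_t$, and $D=\i\p_t$, so that $D\e^{-\i\tau t}=\tau\e^{-\i\tau t}$.

- $O(h^\infty)$ means $O(h^N)$ for every $N$ as $h\to0$.

- $\Sigma$ is $\rr$ or $\rr/2\pi\zz$, and $M_0=\rr_t\times\Sigma_x$ carries the metric $\eta=-dt^2+dx^2$. We set $x^\pm=t\pm x$ and $\p_\pm=\frac12(\p_t\pm\p_x)$.

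\section{Globally hyperbolic spacetimes of dimension two}\label{sec:geo}

\subsection{Conformal charts}
Let $\Sigma$ be diffeomorphic to the Cauchy surfaces of $M$. A \emph{chart} is a conformal embedding of $M$ onto a causally convex open subset of $M_0$ which preserves orientation and time orientation. It is \emph{adapted} if its image contains $\{t=0\}$. Given a chart, we identify $M$ with its image and write $g=\Omega^2\eta$.

Let $\cG$ be the group of maps $(x^+,x^-)\mapsto(F_+(x^+),F_-(x^-))$ of $M_0$ such that $F_\pm'>0$ and $F_\pm-{\rm id}\in\coinf(\Sigma)$. On the circle this means that $F_\pm-{\rm id}$ is periodic. The next lemma is well known, see e.g. \cite{BGS}.

\begin{lemma}\label{l:chart}
Adapted charts exist. On a compact subset of $M$, any two charts differ by an element of $\cG$.
\end{lemma}
\begin{proof}
Identify a smooth spacelike Cauchy surface \cite{BS} with $\Sigma$ and pass to the universal cover. The two null geodesics through a point meet this surface once and transversally, at points which we call $x^+$ and $-x^-$. The functions $x^\pm$ are smooth, with independent null differentials. Each is strictly monotone on the level curves of the other, and these curves are connected. So they define a conformal embedding, which descends to $M$.

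A causal curve of $M_0$ which starts in $M$ and runs towards $\{t=0\}$ cannot leave $M$ before reaching it, because $\{t=0\}$ is a Cauchy surface of $M$. This gives causal convexity.

Any other chart preserves the two null foliations, so it is given by functions $F_\pm(x^\pm)$ with $F_\pm'>0$. On the circle, $F_\pm-{\rm id}$ is periodic, since an embedded closed spacelike curve winds once around $M_0$. On the line, we modify $F_\pm$ outside a large interval.
\end{proof}

\subsection{The sets $\Gamma_n$}
In a chart we write covectors as $k=-k^+dx^+-k^-dx^-$, so that the closed future cone is $\{k^+\ge0,\ k^-\ge0\}$. For $\Lambda\ge1$, let $\Gamma_n(\Lambda)$ be the set of nonzero $(z_1,k_1;\dots;z_n,k_n)$ such that, for both signs,
\begin{equation}\label{e:cone}
\sum_{i\le j}\Lambda^{j-i}k_i^\pm\ge0,\qquad\sum_{i\ge j}\Lambda^{i-j}k_i^\pm\le0,\qquad1\le j\le n.
\end{equation}
For $\Lambda=1$ this says that $\sum_ik_i=0$ and that all partial sums $k_1+\dots+k_j$ lie in the closed future cone.

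\begin{lemma}\label{l:cone}
\begin{enumerate}
\item If $(M,g)$ has nontrivial holonomy, then $\Gamma_n(\Lambda)\subset\Gamma_n$ for every chart and every $\Lambda$.
\item If $(M,g)$ has trivial holonomy, there is a chart in which $\Omega$ is constant. In this chart $\Gamma_n(1)\subset\Gamma_n$.
\end{enumerate}
\end{lemma}
\begin{proof}
Parallel transport along a curve multiplies $k^+$ and $k^-$ by positive factors, which for a loop are inverse to each other.

(1) We treat each sign separately. Inserting powers of a loop, we can join two given points by curves with arbitrarily small and arbitrarily large factors. Hence, for $i<j$ and any $b,b'>0$, there is a pair of edges which contributes $b$ to $k_i^\pm$, $-b'$ to $k_j^\pm$, and nothing else.

If the $k_i^\pm$ are not all zero, \eqref{e:cone} shows that the first nonzero one, of index $i_0$, is positive, and that the last one, of index $i_1$, is negative. Let $\delta>0$ be small and $i_0<i<i_1$. If $k_i^\pm>0$ we join $i$ to $i_1$ with $(b,b')=(k_i^\pm,\delta)$. If $k_i^\pm<0$ we join $i_0$ to $i$ with $(b,b')=(\delta,-k_i^\pm)$. A last pair of edges from $i_0$ to $i_1$ supplies what remains of $k_{i_0}^\pm$ and $k_{i_1}^\pm$.

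(2) In an adapted chart, there are parallel one-forms which are positive multiples of $dx^\pm$. Being closed, they equal $F_\pm'(x^\pm)dx^\pm$, and $g$ is a constant multiple of their product. On the circle we normalize $F_\pm'$ to have mean one. Then $F_\pm$ define the required chart. In it constant covectors are parallel, and we join $z_j$ to $z_{j+1}$ by an edge carrying $k_1+\dots+k_j$ whenever this sum is not zero.
\end{proof}

\section{Evolutions with semibounded generators}\label{sec:abs}

\subsection{Definitions}
Let $\cH_1\subset\cH$ be Hilbert spaces, with dense and continuous inclusion. Let $\cH_{-1}\supset\cH$ be the antidual of $\cH_1$, and $\cB=B(\cH_1,\cH_{-1})$ the space of bounded forms on $\cH_1$.

\begin{definition}
A \emph{Hamiltonian} is a map $H\in\cinf(\rr;\cB)$ with symmetric values such that
\begin{equation}\label{e:coer}
(\Psi|H(t)\Psi)\ge c\|\Psi\|_1^2-C\|\Psi\|^2,
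\end{equation}
with $c>0$ and $C$ locally uniform in $t$.
\end{definition}

By Kisy\'nski's theorem \cite{Ki}, a Hamiltonian has a unitary propagator $\cU(t,s)$, strongly continuous on $\cH$ and on $\cH_{\pm1}$. For $\Psi\in\cH_1$, the function $u=\cU(\cdot,s)\Psi$ is the unique solution in $C^0(\rr;\cH_1)\cap C^1(\rr;\cH_{-1})$ of
\[
\dot u+\i Hu=0,\quad u(s)=\Psi.
\]
On a bounded time interval, the norm of $\cU(t,s)$ in $B(\cH_1)$ is controlled by the constants in \eqref{e:coer} and the norms of $H$ and $\dot H$. On such an interval we may assume that $C=0$, since adding a constant to $H$ multiplies solutions by a phase. We then say that $H$ is \emph{coercive}. We set
\[
G_{\rm ret}F(t)=\int_{-\infty}^t\cU(t,s)F(s)ds,\quad G_{\rm adv}F(t)=-\int_t^{\infty}\cU(t,s)F(s)ds,
\]
and $G=G_{\rm ret}-G_{\rm adv}$.

\subsection{Smooth solutions}
The following regularity result is of a type familiar from mixed problems, see \cite{Ka}. It makes no assumption on the domains of the powers of $H(t)$.

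\begin{proposition}\label{p:smooth}
Let $F\in\cinf(\rr;\cH_{-1})$ vanish for $t\le t_0$. Then $u=G_{\rm ret}F$ belongs to $\cinf(\rr;\cH_1)$, and for $I=[t_0,t_1]$,
\begin{equation}\label{e:tame}
\|u\|_{C^k(I;\cH_1)}\le C_k\|F\|_{C^{k+1}(I;\cH_{-1})}.
\end{equation}
If $H$ and $F$ are jointly smooth in $t$ and a parameter $y$, then so is $u$. The analogous statements hold for $G_{\rm adv}$.
\end{proposition}
\begin{proof}
We assume that $H$ is coercive on $I$, so that $H^{-1}$ is smooth with values in $B(\cH_{-1},\cH_1)$. If $F$ is merely $C^1$ and vanishes at $t_0$, the function
\[
-\i H^{-1}F+\i G_{\rm ret}\p_t(H^{-1}F)
\]
lies in $C^0(I;\cH_1)\cap C^1(I;\cH_{-1})$, vanishes at $t_0$ and solves $\dot u+\i Hu=F$. It therefore equals $G_{\rm ret}F$, and
\begin{equation}\label{e:volt}
\|G_{\rm ret}F(t)\|_1\le C\int_{t_0}^t\|\dot F(s)\|_{-1}ds.
\end{equation}
Let $J$ denote integration from $t_0$, and consider in $C^0(I;\cH_1)$ the equation
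\[
w=G_{\rm ret}\Big(F^{(k)}-\i\sum_{j=1}^k\binom kjH^{(j)}J^jw\Big).
\]
By \eqref{e:volt}, the terms containing $w$ are bounded at time $t$ by $C\int_{t_0}^t\|w(s)\|_1ds$. So Picard iteration gives a solution, of norm at most $C\|F\|_{C^{k+1}}$. The function $\tilde u=J^kw$ satisfies $\p_t^k(\p_t\tilde u+\i H\tilde u-F)=0$, and the derivatives of lower order of the bracket vanish at $t_0$. Hence $\tilde u=u$, which proves \eqref{e:tame}.

In the presence of a parameter, \eqref{e:tame} is locally uniform in $y$, and
\[
u_{y'}-u_y=G_{{\rm ret},y'}\big(F_{y'}-F_y-\i(H_{y'}-H_y)u_y\big).
\]
Thus $y\mapsto u_y\in\cinf(I;\cH_1)$ is continuous, and then differentiable, with $\p_yu=G_{\rm ret}(\p_yF-\i\p_yH\,u)$. We conclude by induction on the number of derivatives in $y$.
\end{proof}

Applying $G$ to $\vartheta(t)\Psi$, where $\Psi\in\cH_1$ and $\vartheta$ approximates a Dirac mass, we see that the data of smooth solutions at any given time are dense in $\cH_1$.

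We will also use Duhamel's formula. If $H_r$ is a smooth family of Hamiltonians and $\Psi,\Psi'\in\cH_1$, then
\begin{equation}\label{e:duh}
\p_r(\Psi'|\cU_r(t_1,t_0)\Psi)=-\i\int_{t_0}^{t_1}\big(\cU_r(t,t_1)\Psi'\big|\p_rH_r(t)\,\cU_r(t,t_0)\Psi\big)dt.
\end{equation}
Indeed, the corresponding formula for finite differences shows that $\cU_r\Psi$ is weakly continuous in $r$ in $\cH$, hence in $\cH_1$, and one can pass to the limit.

\subsection{The energy of a family of functions}
Let $\cK$ be a Hilbert space. A family $u=(u_h)_{0<h\le1}$ in $\cinf(\rr;\cK)$ is \emph{tempered} if each of its seminorms is bounded by some power of $h^{-1}$. By \eqref{e:tame}, $G_{\rm ret/adv}$ map tempered $\cH_{-1}$-valued families with a fixed compact support to tempered $\cH_1$-valued families.

\begin{definition}
The \emph{energy} $e_u(t_0)\in[-\infty,+\infty]$ of a tempered family $u$ at $t_0$ is the infimum of the numbers $E$ such that
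\[
\|\one_{[E,+\infty[}(hD)\vartheta u_h\|_{L^2(\rr;\cK)}=O(h^\infty)
\]
for all $\vartheta\in\coinf(\rr)$ supported in some neighborhood of $t_0$.
\end{definition}

A family independent of $h$ has $e_u\le0$, and $e_{u+u'}\le\max(e_u,e_{u'})$.

\begin{lemma}\label{l:energy}
Let $u$ be tempered, let $(B_h)$ be bounded in $\cinf(\rr;B(\cK,\cK'))$, and let $\sigma$ be a smooth function with $\dot\sigma>0$. Let $(a_h)$ be a bounded family of real numbers with $a_h\le a$. Then $u_h'(t)=\e^{-\i a_ht/h}B_h(t)u_h(\sigma(t))$ satisfies
\[
e_{u'}(t)\le a+\dot\sigma(t)\,e_u(\sigma(t)).
\]
\end{lemma}
\begin{proof}
The exponential translates the spectrum of $hD$ by $a_h$, so we may assume $a_h=a=0$. Let $E'>e_u(\sigma(t_0))$ and $E>\dot\sigma(t_0)E'$. If $\vartheta$ is supported close to $t_0$, then in $\vartheta u_h'$ we can replace $u_h$ by $\one_{]-\infty,E'[}(hD)\vartheta_1u_h$, for a suitable cutoff $\vartheta_1$, with an error $O(h^\infty)$ in $L^2$. In the Fourier variables, the map $w\mapsto\vartheta B_h(w\circ\sigma)$ has the kernel
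\[
\frac1{2\pi}\int\e^{\i(\tau t-\tau'\sigma(t))}\vartheta(t)B_h(t)dt.
\]
For $h\tau\ge E$ and $h\tau'\le E'$, the derivative of the phase on $\supp\vartheta$ is
\[
(\tau-E/h)+\dot\sigma\,(E'/h-\tau')+(E-\dot\sigma E')/h\ge c\,(|\tau|+|\tau'|+h^{-1}).
\]
Integrating by parts, we find that the kernel is $O((|\tau|+|\tau'|+h^{-1})^{-N})$ there, for every $N$.
\end{proof}

\subsection{An inequality of Egorov type}
The next theorem says that the energy grows at most at the rate given by Gronwall's inequality, and that a source of negative energy produces no solution. The proof is a positive commutator argument, in the spirit of Ivrii's treatment of symmetric systems \cite{Iv}.

\begin{theorem}\label{th:egorov}
Let $I$ be a bounded open interval and $H$ a Hamiltonian such that $\pm\dot H\le\kappa H+C$ near $\bar I$, with $\kappa>0$. Set $\Lambda=\e^{\kappa|I|}$. Let $F$ be a tempered $\cH_{-1}$-valued family, supported in a fixed compact subset of $I$, with $e_F\le E$. Let $u=GF$.
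\begin{enumerate}
\item If $E\ge0$, then $e_u\le\Lambda E$ on $I$, the energy being computed in $\cH_1$.
\item If $E<0$, then $\|u_h(t)\|=O(h^\infty)$ for all $t$.
\end{enumerate}
\end{theorem}
\begin{proof}
The proof has three steps.

{\it Step 1}: we assume instead that $H$ is coercive, constant near $\pm\infty$, and that $\dot H\le0$ on $\rr$. We show that $G_{\rm ret}F$ has energy at most $E$, for either sign of $E$.

Put $w=\e^{-t}G_{\rm ret}F$ and $f=\e^{-t}F$, so that
\begin{equation}\label{e:damped}
(D-H+\i)w=\i f.
\end{equation}
For large $t$ the derivatives of $G_{\rm ret}F$ solve an autonomous homogeneous equation. Hence $w$ and $Dw$ are polynomially bounded in $L^2(\rr;\cH_1)$. In this step all scalar products include integration in $t$.

Let $S$ be the set of real smooth functions $\chi$ with $\supp\chi\subset\,]E,+\infty[$ and $\chi'\in\coinf(\rr)$, and write $\chi_h=\chi(hD)$. By a partition of unity, $\chi_hf=O(h^\infty)$ in $L^2(\rr;\cH_{-1})$ for $\chi\in S$. If $B$ is $H$ or $\dot H$, the Fourier kernel of $[\chi_h,B]$ is
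\[
\frac1{2\pi}\,\frac{\chi(h\tau)-\chi(h\tau')}{\tau-\tau'}\int\e^{\i(\tau-\tau')t}\,\i\dot B(t)dt,
\]
and the integral decreases rapidly in $\tau-\tau'$. Schur's test gives, as operators from $L^2(\rr;\cH_1)$ to $L^2(\rr;\cH_{-1})$,
\begin{equation}\label{e:comm}
[\chi_h,B]=\i h\dot B\chi_h'+O(h^2),\qquad[\chi_h,B]=\tilde\chi_h[\chi_h,B]\tilde\chi_h+O(h^\infty).
\end{equation}
Here $\tilde\chi\in S$ is any compactly supported function equal to $1$ near $\supp\chi'$.

Consider the statement
\[
({\rm S}_a)\qquad\|\chi_hw\|_{L^2(\rr;\cH_1)}=O(h^a)\ \hbox{ for all compactly supported }\chi\in S.
\]
It holds for some $a\in\rr$. We show that it implies $({\rm S}_{a+1/2})$. Let $\zeta\in S$ have compact support and let $\theta(\tau)=\int_{-\infty}^\tau\zeta^2$. We pair \eqref{e:damped} with $\theta_hw$ and take imaginary parts. By \eqref{e:comm} and $({\rm S}_a)$,
\[
(w|\theta_hw)=\frac1{2\i}(w|[\theta_h,H]w)+O(h^\infty)=\frac h2(\zeta_hw|\dot H\zeta_hw)+O(h^{2a+2}).
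\]
The first term on the right is nonpositive. Every $\chi\in S$ satisfies $\chi^2\le\theta$ for some such $\theta$, hence
\begin{equation}\label{e:gain}
\|\chi_hw\|_{L^2(\rr;\cH)}=O(h^{a+1}),\quad\chi\in S.
\end{equation}
Next we pair \eqref{e:damped} with $\chi_h^2w$ and take real parts. Using \eqref{e:comm} and $({\rm S}_a)$ again,
\begin{equation}\label{e:ell}
c\|\chi_hw\|^2_{L^2(\rr;\cH_1)}\le(\chi_hw|H\chi_hw)=(\chi_hw|D\chi_hw)+O(h^{2a+1}),\quad\chi\in S.
\end{equation}
If $\chi$ has compact support, then $|D|\le Ch^{-1}$ on the range of $\chi_h$, and the right hand side is $O(h^{2a+1})$ by \eqref{e:gain}. This is $({\rm S}_{a+1/2})$.

Thus \eqref{e:gain} and \eqref{e:ell} hold for all $a$. Since $Dw$ is polynomially bounded, they give $\chi_hw=O(h^\infty)$ in $L^2(\rr;\cH_1)$ for every $\chi\in S$. The claim now follows from the kernel estimate in the proof of Lemma \ref{l:energy}.

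{\it Step 2}: we return to the assumptions of the theorem. Adding a constant to $H$, we may assume that $H$ is coercive and $\pm\dot H\le\kappa H$ near $\bar I$. By Lemma \ref{l:energy} this does not change energies. We introduce a new time $\sigma$ by $\dot\sigma=\e^{\kappa(t-\inf I)}$, so that $1\le\dot\sigma\le\Lambda$ on $I$.

In this variable the Hamiltonian is $H/\dot\sigma$, which is nonincreasing. The source is $F/\dot\sigma$, and by Lemma \ref{l:energy} its energy is at most $\max(E,E/\Lambda)$. We compose the new Hamiltonian with a smooth nondecreasing function which is the identity on $\sigma(I)$ and is locally constant outside a small neighborhood of it. This does not change the retarded solution on $\sigma(I)$, and Step 1 applies. Going back to the variable $t$, we obtain on $I$
\begin{equation}\label{e:ret}
e_{G_{\rm ret}F}\le\max(\Lambda E,E/\Lambda).
\end{equation}
Replacing $u(t)$ by $\overline{u(-t)}$, with values in the conjugate Hilbert space, preserves energies and exchanges retarded and advanced solutions. So \eqref{e:ret} also holds for $G_{\rm adv}F$, hence for $u$. This proves (1).

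{\it Step 3}: if $E<0$, then $e_u\le E/\Lambda<0$ on $I$. Let $\vartheta\in\coinf(I)$ be real and nonzero. Since $Du=Hu$, we have, with scalar products in $L^2(\rr;\cH)$,
\[
c\|\vartheta u\|^2\le(\vartheta u|H\vartheta u)=(\vartheta u|D\vartheta u)\le\|\one_{[0,+\infty[}(D)\vartheta u\|\,\|D\vartheta u\|=O(h^\infty).
\]
As $\|u(t)\|$ does not depend on $t$, this proves (2).
\end{proof}

\section{Hamiltonians and fields in the model case}\label{sec:model}

\subsection{Wick polynomials}
Let $\epsilon=(1-\p_x^2)^{1/2}$ on $L^2(\Sigma)$. From now on $\cH$ is the bosonic Fock space over $L^2(\Sigma)$, with time-zero fields $\phi(x)$, $\pi(x)$ and free Hamiltonian $H_0=d\Gamma(\epsilon)$. We identify $\cH$ with $L^2$ of the Gaussian measure of covariance $(2\epsilon)^{-1}$, and $L^r$ refers to this measure. The kernel of the covariance is $C_\Sigma(x-x')$, where
\begin{equation}\label{e:cov}
C_\Sigma(x)=-\tfrac1{2\pi}\log|x|+c_\Sigma+o(1),\quad xC_\Sigma'(x)\to-\tfrac1{2\pi}\quad\hbox{as }x\to0.
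\end{equation}

Let $\varrho=1$ on the circle and $\varrho=(1+x^2)^{-1}$ on the line. Let $\cP$ be the Banach space of polynomials $q(x,\lambda)=\sum_{l\le p}q_l(x)\lambda^l$ with continuous coefficients and finite norm $\max_l\sup|q_l|/\varrho$. Let $\cP_+$ be the set of real $q\in\cP$ with $\inf q_p/\varrho>0$, and let $P_*=\varrho\lambda^p$. We set
\[
W(q)=\int_\Sigma\wick{q(x,\phi(x))}\,dx.
\]
This is the limit of the random variables $W_\delta(q)$ obtained by replacing $\phi$ with $\phi_\delta=j_\delta*\phi$, where $j_\delta$ is an even mollifier supported in $[-\delta,\delta]$. We use two classical facts.

\medskip
(N) \emph{$W:\cP\to L^r$ is continuous for $r<\infty$, and $\e^{-W(q)}\in L^1$ for $q\in\cP_+$.}

\medskip
\noindent This is Nelson's estimate, see \cite[Chap. V]{Si}. Its proof uses only the bounds $\|W(q)-W_\delta(q)\|_{L^r}\le Cr^{p/2}\delta^\alpha$, with $\alpha>0$, and $W_\delta(q)\ge-C|\log\delta|^{p/2}$. The first holds for each monomial, and the second follows by minimizing the integrand at each $x$. Variable coefficients therefore make no difference.

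\medskip
(S) \emph{Let $Y$ be real, with $Y\in L^r$ and $\e^{-rY}\in L^1$ for all $1\le r<\infty$. Then $H_0+Y$ is bounded below and essentially selfadjoint on $\cD_1=\Dom H_0\cap L^4$, and $\e^{-(H_0+Y)}$ maps $L^\infty$ into $\cD_1$.}

\medskip
\noindent See \cite{SH}, or \cite[Thm. X.58]{RS} and its proof.

Let $\cD_0$ be the space of polynomials in the variables $\phi(b)$, with $b$ a Schwartz function on $\Sigma$. It is dense in $L^4$ and invariant under $\e^{-tH_0}$, which is strongly continuous on $L^4$. Hence $\cD_0$ is dense in $\cD_1$ for the norm $\|H_0\Psi\|+\|\Psi\|_{L^4}$. We take for $\cH_1$ the form domain of $H_0+W(P_*)$.

\begin{lemma}\label{l:forms}
\begin{enumerate}
\item $H_0$ and $|W(q)|$, $q\in\cP$, belong to $\cB$, and $W:\cP\to\cB$ is continuous.
\item For $a>0$ and $q\in\cP_+$, the form $aH_0+W(q)$ satisfies \eqref{e:coer}, locally uniformly in $q$.
\end{enumerate}
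\end{lemma}
\begin{proof}
We use the lower bound in (S) three times. With $Y=2W(P_*)$ it gives $H_0\in\cB$. For real $q$, choose $\delta>0$ with $P_*\pm\delta q\in\cP_+$ and take $Y=W(P_*)-\delta|W(q)|$. This is allowed because $\e^{-rY}\le\sum_\pm\e^{-rW(P_*\pm\delta q)}$, and it gives $|W(q)|\in\cB$. The continuity of $W$ follows from (N) and the closed graph theorem. Finally, $Y=(a-\delta)^{-1}W(q-\delta P_*)$ with $\delta$ small gives (2), which is locally uniform by (1).
\end{proof}

For symmetric $H,A\in\cB$ we interpret $\i[H,A]$ as the form $\i(H\Psi'|A\Psi)-\i(A\Psi'|H\Psi)$.

\begin{lemma}\label{l:core}
Let $H=H_0+W(q)$ with $q\in\cP_+$, and $\cH_3=\{\Psi\in\cH_1:H\Psi\in\cH_1\}$. Let $A,A'\in\cB$ be symmetric, with $\|A\Psi\|\le C(\|H_0\Psi\|+\|\Psi\|_{L^4})$ on $\cD_0$. If $\i[H,A]=A'$ on $\cD_0$, then the same holds on $\cH_3$.
\end{lemma}
\begin{proof}
The identity extends to $\cD_1$ by density. Both sides are continuous for the norm $\|\Psi\|_1+\|H\Psi\|_1$ of $\cH_3$. The subspace $\e^{-H}L^\infty$ is dense in $\cH_3$ by the spectral theorem, and is contained in $\cD_1$ by (S).
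\end{proof}

\subsection{The model Hamiltonian and its Hadamard vectors}

\begin{definition}
An \emph{admissible interaction} is a polynomial $P(t,x,\lambda)=\sum_{l\le p}P_l(t,x)\lambda^l$ with real coefficients in $\cinf(M_0)$ such that, locally uniformly in $t$, the $P_l$ and all their derivatives are $O(\varrho)$ and $P_p\ge c\varrho$ with $c>0$. The associated \emph{model Hamiltonian} is
\[
H(t)=H_0+W(P(t)).
\]
\end{definition}

By Lemma \ref{l:forms} this is a Hamiltonian. We write $\cU_P$ for its propagator when $P$ needs to be specified.

Let $T_y=\e^{-\i y\Pi}$ be the group of spatial translations, with the sign chosen so that $T_yW(q)T_{-y}=W(q(\cdot+y))$. It commutes with $H_0$, and $|\Pi|\le H_0$. By Lemma \ref{l:forms} it is locally bounded on $\cH_{\pm1}$, and $T_yH(t)T_{-y}$ is smooth in $(t,y)$ with values in $\cB$. We call a function $u(t)$ with values in $\cH_1$ or $\cH_{-1}$ \emph{regular} if $T_yu(t)$ is smooth in $(t,y)$.

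\begin{definition}
$\Psi\in\cH_1$ is a \emph{Hadamard vector} for $P$ if $\cU_P(\cdot,0)\Psi$ is regular in $\cH_1$. The space of Hadamard vectors is denoted by $\cD(P)$.
\end{definition}

\begin{lemma}\label{l:reg}
Let $H$ be any Hamiltonian such that $T_yH(t)T_{-y}$ is smooth in $(t,y)$. If $F$ is regular in $\cH_{-1}$ and compactly supported, then $GF$ is regular in $\cH_1$. A solution of $\dot u+\i Hu=0$ which is regular on some open interval is regular on $\rr$.
\end{lemma}
\begin{proof}
For the first claim, apply Prop. \ref{p:smooth} to $T_yHT_{-y}$ and $T_yF$. For the second, note that $u=G(\vartheta u)$ whenever $\vartheta\in\coinf(\rr)$ has integral one.
\end{proof}

\subsection{Field operators}
A \emph{test polynomial} is a polynomial $q(t,x,\lambda)$ of degree at most $p$ with coefficients in $\coinf(M_0)$. For $\Psi\in\cD(P)$ we set
\begin{equation}\label{e:field}
\Phi_P(q)\Psi=\int\cU(0,t)W(q(t))\,\cU(t,0)\Psi\,dt,
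\end{equation}
the integral being taken in $\cH_{-1}$. We often drop the index $P$.

\begin{proposition}\label{p:fields}
The space $\cD(P)$ is dense in $\cH$ and invariant under $\Phi(q)$, and $\Phi(\bar q)\subset\Phi(q)^*$. For $\Psi\in\cD(P)$, the vector $\Phi(q_1)\cdots\Phi(q_n)\Psi$ depends continuously on $q_1,\dots,q_n$. Moreover
\begin{equation}\label{e:feq}
\Phi\big((\p_t^2f-\p_x^2f+f)\lambda+f\p_\lambda P\big)=0,\quad f\in\coinf(M_0).
\end{equation}
\end{proposition}
\begin{proof}
Density follows from Lemma \ref{l:reg} applied to $F=\vartheta(t)\Psi_0$, with $\Psi_0\in\cD_0$ and $\vartheta$ close to a Dirac mass. If $u=\cU(\cdot,0)\Psi$, then
\[
\cU(\cdot,0)\Phi(q)\Psi=G(W(q)u).
\]
So invariance follows from Lemma \ref{l:reg}, and continuity from \eqref{e:tame}. Symmetry is clear from \eqref{e:field}.

For real $b\in\coinf(\Sigma)$ we have on $\cD_0$
\[
\i[H(t),\phi(b)]=\pi(b),\qquad\i[H(t),\pi(b)]=-\phi(\epsilon^2b)-W(b\,\p_\lambda P(t)).
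\]
Smooth solutions $u,u'$ satisfy $Hu,Hu'\in\cH_1$. By Lemma \ref{l:core}, these commutators therefore give the first two derivatives of $(u'(t)|\phi(b)u(t))$. This proves \eqref{e:feq} for $f=a(t)b(x)$, and the general case follows by continuity.
\end{proof}

\subsection{Finite speed of propagation}
For compact $B\subset\Sigma$, let $B_r=B+[-r,r]$. Let $\cA(B)$ be the intersection over $r>0$ of the von Neumann algebras generated by $\e^{\i\phi(b)}$ and $\e^{\i\pi(b)}$, with $b$ real and supported in $B_r$. The next lemma is Segal's argument \cite{Se,GJ}.

\begin{lemma}\label{l:speed}
If $A\in\cA(B)$, then $\cU(s,t)A\,\cU(t,s)\in\cA(B_{|t-s|})$. This operator depends only on the values of $P$ near the union of the causal segments joining $\{t\}\times B$ to $\{s\}\times\Sigma$.
\end{lemma}
\begin{proof}
The free evolution for a time $r$ maps $\cA(B)$ into $\cA(B_{|r|})$. Let $q\in\cP$ be real. Approximating $W$ by $W_\delta$, we see that $\e^{\i W(q)}$ belongs to $\cA(\supp q)$ if $q$ has compact support, and commutes with $\cA(B)$ if $q$ vanishes near $B$. Splitting $q$ with a cutoff, we deduce that conjugation by $\e^{\i W(q)}$ preserves $\cA(B)$, and that its action there depends only on $q$ near $B$.

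By (S) and Trotter's formula, the lemma therefore holds if $H$ is piecewise constant in time. Let $\cU_n$ be the propagator obtained by freezing $H$ on intervals of length $1/n$. On a bounded interval we may assume that $H$ is coercive and $H(t')\le(1+C|t-t'|)H(t)$. So $\cU_n$ is bounded on $\cH_1$, uniformly in $n$. Duhamel's formula gives $(\Psi'|(\cU_n-\cU)\Psi)=O(1/n)$ for $\Psi,\Psi'\in\cH_1$. Hence $\cU_n\to\cU$ strongly, by unitarity, and the lemma follows.
\end{proof}

For a relatively compact open set $O\subset M_0$, let $K_O$ be the union of the causal segments joining $\bar O$ to $\{t=0\}$, and let $B_O=K_O\cap\{t=0\}$. Both sets are compact.

\begin{proposition}\label{p:local}
\begin{enumerate}
\item If $q$ and $q'$ have causally disjoint supports, then $\Phi(q)$ and $\Phi(q')$ commute on $\cD(P)$.
\item If $q_1,\dots,q_n$ are supported in $O$, then $(\Psi|\Phi(q_1)\cdots\Phi(q_n)\Psi)$ depends only on the values of $P$ near $K_O$ and on the restriction of $(\Psi|\cdot\Psi)$ to $\cA(B_O)$.
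\end{enumerate}
\end{proposition}
\begin{proof}
By continuity it suffices to consider real test polynomials of the form $q=a(t)q^0(x,\lambda)$. Write $W=W(q^0)$ and $W^m=W\one_{\{|W|\le m\}}\in\cA(\supp q^0)$. By Lemma \ref{l:forms},
\[
\|(W-W^m)\Psi\|_{-1}\le C\big\||W|^{1/2}\one_{\{|W|>m\}}\Psi\big\|\to0\quad\hbox{as }m\to\infty,
\]
uniformly on compact subsets of $\cH_1$. Let $\Phi^m(q)$ be the bounded operator obtained by replacing $W$ with $W^m$ in \eqref{e:field}. By \eqref{e:tame} with $k=0$, $\Phi^m(q)\Psi\to\Phi(q)\Psi$ for every $\Psi\in\cD(P)$. Both claims hold for the operators $\Phi^m(q)$, by Lemma \ref{l:speed}. We then remove the truncations one at a time, starting from the right.
\end{proof}

\subsection{Conformal covariance}
We now show that changes of chart are unitarily implemented and preserve Hadamard vectors. The method is to prove that the Tomonaga-Schwinger evolution does not depend on the path. Related arguments were used for Lorentz transformations in \cite{CJ} and for the free field in \cite{TV}.

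For $\psi\in\cG$, write $\psi^*\eta=\Omega_\psi^2\eta$ and set
\begin{equation}\label{e:transf}
\psi^\sharp q=\Omega_\psi^2\exp\Big(\frac{\log\Omega_\psi}{4\pi}\p_\lambda^2\Big)(q\circ\psi),\qquad P^\psi=\psi^\sharp\big(P+\tfrac12\lambda^2\big)-\tfrac12\lambda^2.
\end{equation}
These are right actions of $\cG$ on test polynomials and on admissible interactions. The derivative of the second along a vector field
\begin{equation}\label{e:X}
X=a_+(x^+)\p_++a_-(x^-)\p_-=X^0\p_t+X^1\p_x,\quad a_\pm\in\coinf(\Sigma;\rr),
\end{equation}
is
\[
\delta_XP=\p_t(X^0P)+\p_x(X^1P)+\p_xX^1\Big(\lambda^2+\frac1{4\pi}(\p_\lambda^2P+1)\Big).
\]
We introduce the forms on $\cD_0$
\[
L_X(t)=\int_\Sigma\wick{\tfrac12X^0\big(\pi^2+(\p_x\phi)^2+\phi^2\big)+X^1\pi\p_x\phi}\,dx,\qquad A_X=L_X+W(X^0P).
\]

\begin{lemma}\label{l:ward}
$L_X(t)$ belongs to $\cB$ and to $B(\Dom H_0,\cH)$, and it depends continuously on $X^0(t),X^1(t)\in\coinf(\Sigma)$. On $\cD_0$ one has
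\begin{equation}\label{e:ward}
\p_tA_X+\i[H,A_X]=W(\delta_XP).
\end{equation}
\end{lemma}

The computation is given in Appendix \ref{app}.

\begin{theorem}\label{th:cov}
Let $P$ be admissible, $\psi\in\cG$, and $K\subset M_0$ compact. Then there is a unitary $Z$ on $\cH$ with $Z\cD(P)=\cD(P^\psi)$ and
\[
Z\Phi_P(q)=\Phi_{P^\psi}(\psi^\sharp q)Z
\]
for all test polynomials $q$ supported in $K$.
\end{theorem}
\begin{proof}
Let $\psi_s=(1-s){\rm id}+s\psi\in\cG$ for $s\in[0,1]$. Then $\p_s\psi_s=d\psi_s(X_s)$, with $X_s$ of the form \eqref{e:X}. Choose $T$ such that $\psi_s^{-1}(K)\subset\{|t|<T-1\}$ for all $s$. We may assume that $q$ is real. For small $\varepsilon$, let $H(s,t)$ be the model Hamiltonian of $(P+\varepsilon q)^{\psi_s}$, let $\cU_s^\varepsilon$ be its propagator, and let $A(s,t)$ be the corresponding form $A_{X_s}(t)$. By Lemmas \ref{l:ward} and \ref{l:core},
\begin{equation}\label{e:flat}
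\i[H,A]=\p_sH-\p_tA\ \hbox{ on }\cH_3,
\end{equation}
where the space $\cH_3$ depends on $(s,t,\varepsilon)$.

{\it Step 1}: let $\hat H=H+C$ be coercive for $s\in[0,1]$ and $|t|\le T$. Since $\hat H$ maps $\cH_3$ onto $\cH_1$, \eqref{e:flat} gives
\[
A\Psi=\hat H^{-1}\big(A\hat H\Psi-\i(\p_sH-\p_tA)\Psi\big),\quad\Psi\in\cH_3.
\]
Hence $\|A\Psi\|_1\le C'\|\hat H\Psi\|_1$ on $\cH_3$. It follows that there is $\mu_0>0$ such that for $|\mu|\le\mu_0$, the form $\hat H+\mu A$ is coercive and maps $\cH_3$ onto $\cH_1$. In particular
\begin{equation}\label{e:H3}
\Psi\in\cH_1,\ (H+\mu A)\Psi\in\cH_1\ \Rightarrow\ \Psi\in\cH_3.
\end{equation}
We can choose $\mu_0$ independent of $s\in[0,1]$, $|t|\le T$ and $q$, provided $\varepsilon$ is small enough depending on $q$. By subdividing $[0,1]$, it suffices to construct a unitary relating $\psi_{s_0}$ to $\psi_{s_1}$ when $0<s_1-s_0\le\mu_0/2$.

{\it Step 2}: let $\sigma_0(t)$ and $\sigma_1(t)$ be smooth functions which increase from $s_0$ to $s_1$ with slope at most $\mu_0$, the first within $]-T,-T+1[$ and the second within $]T-1,T[$. Set
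\[
\sigma_r=(1-r)\sigma_0+r\sigma_1,\qquad\tilde H_r(t)=H(\sigma_r(t),t)+\dot\sigma_r(t)A(\sigma_r(t),t),\quad r\in[0,1].
\]
By Step 1 this is a smooth family of Hamiltonians. We claim that its propagator $\tilde\cU_r^\varepsilon(T,-T)$ does not depend on $r$.

Let $u,u'$ be smooth solutions for $\tilde H_r$. They take values in $\cH_3$ by \eqref{e:H3}, so \eqref{e:flat} yields
\[
\frac d{dt}(u'|Au)=\big(u'\big|(\p_sH+\dot\sigma_r\p_sA)u\big).
\]
Since $\p_r\tilde H_r=\p_r\sigma_r\,(\p_sH+\dot\sigma_r\p_sA)+\p_r\dot\sigma_r\,A$, we get
\[
(u'|\p_r\tilde H_r\,u)=\frac d{dt}\big(\p_r\sigma_r\,(u'|Au)\big).
\]
As $\p_r\sigma_r(\pm T)=0$, the right hand side of \eqref{e:duh} vanishes for data of smooth solutions. By density it vanishes for all data in $\cH_1$, which proves the claim.

{\it Step 3}: put
\[
Z^\varepsilon=\cU_{s_1}^0(0,T)\,\tilde\cU_r^\varepsilon(T,-T)\,\cU_{s_0}^0(-T,0),\qquad S_s^\varepsilon=\cU_s^0(0,T)\,\cU_s^\varepsilon(T,-T)\,\cU_s^0(-T,0).
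\]
The unitary $Z=Z^0$ does not depend on $q$. Since $\tilde H_r(t)$ equals $H(s_0,t)$ for $t\le-T$ and $H(s_1,t)$ for $t\ge T$, Lemma \ref{l:reg} shows that $Z$ maps $\cD(P^{\psi_{s_0}})$ onto $\cD(P^{\psi_{s_1}})$.

For $|t|\ge T-1$, neither $H$ nor $A$ depends on $\varepsilon$. Computing $Z^\varepsilon$ first with $r=0$ and then with $r=1$, we therefore obtain
\[
S_{s_1}^\varepsilon Z=Z^\varepsilon=ZS_{s_0}^\varepsilon.
\]
By \eqref{e:duh}, the derivative of $S_s^\varepsilon$ at $\varepsilon=0$, as a form on Hadamard vectors, is $-\i\Phi_{P^{\psi_s}}(\psi_s^\sharp q)$. Differentiating the last identity completes the proof.
\end{proof}

\subsection{The wave front set}
Let $q_1,\dots,q_n$ be polynomials of degree at most $p$ with real smooth coefficients on $M_0$, and let $\Psi\in\cD(P)$. By Prop. \ref{p:fields} and the kernel theorem,
\[
\omega(f_1\otimes\dots\otimes f_n)=(\Psi|\Phi(f_1q_1)\cdots\Phi(f_nq_n)\Psi)
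\]
defines a distribution on $M_0^n$.

\begin{theorem}\label{th:wf}
Let $I$ be a bounded open interval and
\[
\kappa>\sup_{I\times\Sigma}\big(|\p_t\log P_p|+|\p_x\log P_p|\big).
\]
Then the part of $\WF(\omega)$ over $(I\times\Sigma)^n$ is contained in $\Gamma_n(\Lambda)$, where $\Lambda=\e^{\kappa|I|}$.
\end{theorem}
\begin{proof}
Let $(z_1,k_1;\dots;z_n,k_n)\in\WF(\omega)$ with $z_i\in I\times\Sigma$, and let $X=\p_t+\nu\p_x$ with $|\nu|<1$. We will prove that
\begin{equation}\label{e:goal}
\sum_{i\ge j}\Lambda^{i-j}k_i\cdot X\ge0,\quad1\le j\le n.
\end{equation}
Since $\Lambda$ does not depend on $\nu$, letting $\nu\to\pm1$ gives the second half of \eqref{e:cone}. The first half follows by complex conjugation, which reverses the order of the fields and the signs of the covectors.

{\it Step 1}: we pass to the frame moving along $X$. The operators $T_{\nu t}\,\cU(t,s)T_{-\nu s}$ are the propagator of
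\[
H^\nu(t)=H_0+\nu\Pi+W\big(P(t,\cdot+\nu t)\big).
\]
Since $H_0+\nu\Pi\ge(1-|\nu|)H_0$, this is a Hamiltonian by Lemma \ref{l:forms}. For $t$ near $\bar I$, the polynomials $(\kappa P\mp XP)(t,\cdot+\nu t)$ belong to $\cP_+$, by the choice of $\kappa$. Using Lemma \ref{l:forms} again,
\[
\kappa H^\nu\mp\dot H^\nu\ge\kappa(1-|\nu|)H_0+W\big((\kappa P\mp XP)(t,\cdot+\nu t)\big)\ge-C_\nu.
\]
Thus Thm. \ref{th:egorov} applies to $H^\nu$. We denote the corresponding operator $G$ by $G^\nu$.

{\it Step 2}: suppose that \eqref{e:goal} fails, and let $j$ be the largest index for which it does. Choose $a_i>k_i\cdot X$ so close to $k_i\cdot X$ that the numbers
\[
E_{n+1}=0,\qquad E_i=a_i+\Lambda E_{i+1}
\]
satisfy $E_j<0$. By maximality of $j$, $E_i\ge0$ for $i>j$.

Take $f_i\in\coinf(I\times\Sigma)$ with small support and $f_i(z_i)\ne0$. Let $(\tau_i,\xi_i)$ be arbitrary functions of $h$ with values in a small neighborhood of the components of $k_i$, so that $\tau_i+\nu\xi_i\le a_i$. Using $x$ as a local coordinate on $\supp f_i$, put
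\[
\Phi_i=\Phi\big(\e^{-\i(\tau_it+\xi_ix)/h}f_iq_i\big),\qquad u_i(t)=T_{\nu t}\,\cU(t,0)\Phi_i\cdots\Phi_n\Psi.
\]
The function $u_{n+1}(t)=T_{\nu t}\,\cU(t,0)\Psi$ is smooth because $\Psi$ is a Hadamard vector, so $e_{u_{n+1}}\le0$. Moreover $u_i=G^\nu F_i$, where
\[
F_i=\e^{-\i(\tau_i+\nu\xi_i)t/h}B_iu_{i+1},\qquad B_i(t)=W\big(\e^{-\i\xi_ix/h}(f_iq_i)(t,x+\nu t)\big).
\]
The norm of $\cP$ involves no derivative in $x$. Hence $B_i$ is bounded in $\coinf(I;\cB)$ uniformly in $h$, and all the families $u_i$, $F_i$ are tempered.

If $e_{u_{i+1}}\le\Lambda E_{i+1}$ on $I$, then $e_{F_i}\le E_i$ by Lemma \ref{l:energy}. For $i>j$, Thm. \ref{th:egorov} (1) then gives $e_{u_i}\le\Lambda E_i$ on $I$. By descending induction $e_{F_j}\le E_j<0$, and Thm. \ref{th:egorov} (2) yields
\[
\|\Phi_j\cdots\Phi_n\Psi\|=\|u_j(0)\|=O(h^\infty).
\]
The vector $\Phi_{j-1}^*\cdots\Phi_1^*\Psi$ is polynomially bounded by Prop. \ref{p:fields}. So $(\Psi|\Phi_1\cdots\Phi_n\Psi)=O(h^\infty)$. As $(\tau_i,\xi_i)$ were arbitrary functions of $h$, this holds uniformly for covectors near $(k_1,\dots,k_n)$. This contradicts the assumption that our point lies in $\WF(\omega)$.
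\end{proof}

\section{Hadamard states}\label{sec:had}
In this section we assume Hypothesis \ref{hyp} and prove Thm. \ref{th:main}.

\subsection{Reduction to the model case}
Fix a chart. On a slice $\{t={\rm const}\}$, the geodesic distance between nearby points is $\Omega|x-x'|(1+o(1))$. By \eqref{e:cov}, the difference between $C_\Sigma$ and $-\frac1{2\pi}\log$ of this distance tends on the diagonal to
\[
\gamma=c_\Sigma+\tfrac1{2\pi}\log\Omega.
\]
Wick ordering with respect to the geodesic distance thus amounts to applying $\e^{\gamma\p_\lambda^2/2}$ to a polynomial and then Wick ordering with respect to $C_\Sigma$. Accordingly we set on $M$
\begin{equation}\label{e:PM}
P_M=\Omega^2\e^{\gamma\p_\lambda^2/2}V-\tfrac12\lambda^2,\qquad Q_l=\Omega^2\e^{\gamma\p_\lambda^2/2}\lambda^l.
\end{equation}
The factor $\Omega^2$ is the volume density, and the term $-\frac12\lambda^2$ cancels the auxiliary mass in $H_0$. So $P_M$ is the interaction corresponding to \eqref{e:formal}. Its leading coefficient is $V_p\Omega^2>0$.

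\begin{definition}\label{def:had}
A family of distributions $\omega_{l_1\dots l_n}\in\cD'(M^n)$ is a \emph{Hadamard state} if, for every relatively compact open set $O\subset M$, there are an admissible interaction $P$ equal to $P_M$ on $O$ and a unit vector $\Psi\in\cD(P)$ such that
\begin{equation}\label{e:rep}
\omega_{l_1\dots l_n}(f_1\otimes\dots\otimes f_n)=\big(\Psi\big|\Phi_P(f_1Q_{l_1})\cdots\Phi_P(f_nQ_{l_n})\Psi\big)
\end{equation}
for all $n$, all $l_i$ and all $f_i\in\coinf(O)$. We then say that $(P,\Psi)$ \emph{represents} $\omega$ on $O$.
\end{definition}

\begin{proposition}\label{p:indep}
The notion of Hadamard state does not depend on the chart. Every Hadamard state is a state in the sense of \ref{ss:fields}.
\end{proposition}
\begin{proof}
By Lemma \ref{l:chart}, the transition map from a second chart to the first agrees near $\bar O$ with some $\psi\in\cG$. The conformal factor of the second chart is $(\Omega\circ\psi)\Omega_\psi$ there. Comparing \eqref{e:PM} with \eqref{e:transf}, we see that $P_M$ and $fQ_l$ are replaced by $P_M^\psi$ and $\psi^\sharp(fQ_l)$. By Thm. \ref{th:cov}, if $(P,\Psi)$ represents $\omega$ on $O$ in the first chart, then $(P^\psi,Z\Psi)$ does so in the second.

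Any finite set of test functions is supported in some $O$. Positivity and hermiticity therefore follow from \eqref{e:rep}. Since $M$ is causally convex in $M_0$, property $i)$ of \eqref{e:axioms} follows from Prop. \ref{p:local} (1). Property $ii)$ is \eqref{e:feq}, because $-\Omega^2\nabla^a\nabla_a=\p_t^2-\p_x^2$ and $\lambda+\p_\lambda P_M=\sum_llV_lQ_{l-1}$.
\end{proof}

\subsection{Construction of Hadamard states}
We adapt the deformation argument of \cite{FNW}. Note that in an adapted chart, $K_O\subset M$ for every relatively compact open $O\subset M$.

\begin{theorem}\label{th:exist}
Hadamard states exist.
\end{theorem}
\begin{proof}
We work in an adapted chart. Choose $\chi_j\in\coinf(M;[0,1])$ such that, on any given compact subset of $M$, $\chi_j=1$ for large $j$. Choose $\chi\in\cinf(M_0;[0,1])$ equal to $1$ near $\{t=0\}$ and supported in $M\cap\{|t|<1\}$. The interactions
\[
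P^j=P_*+\chi_j(P_M-P_*),\qquad\tilde P^j=P_*+\chi\chi_j(P_M-P_*)
\]
are admissible. They coincide for small $|t|$, and $\tilde P^j=P_*$ for $t\le-1$. Fix a unit vector $\Psi\in\cD(P_*)$ and set
\[
\Psi_j=\cU_{\tilde P^j}(0,-1)\,\cU_{P_*}(-1,0)\Psi.
\]
By Lemma \ref{l:reg}, $\Psi_j\in\cD(\tilde P^j)=\cD(P^j)$.

Let $O\subset M$ be open and relatively compact. On any compact subset of $M_0$, $\tilde P^j$ is independent of $j$ for large $j$. By Lemma \ref{l:speed}, so is the restriction of $(\Psi_j|\cdot\Psi_j)$ to $\cA(B_O)$. Also $P^j=P_M$ near $K_O$ for large $j$. By Prop. \ref{p:local} (2), the right hand side of \eqref{e:rep} for the pair $(P^j,\Psi_j)$ is therefore independent of $j\ge j(O)$. These limiting values define a Hadamard state.
\end{proof}

The same argument shows that the extension $P$ in Def. \ref{def:had} can be prescribed.

\begin{lemma}\label{l:ext}
Let $\omega$ be a Hadamard state and $O\subset M$ a relatively compact open set. There is a relatively compact open set $O'\supset O$ such that, in any chart and for any admissible $P$ equal to $P_M$ on $O'$, some pair $(P,\Psi)$ represents $\omega$ on $O$.
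\end{lemma}
\begin{proof}
The map $P\mapsto P^\psi$ is a bijection of the set of admissible interactions. As in the proof of Prop. \ref{p:indep}, it therefore suffices to treat one adapted chart. Let $O'$ be a relatively compact neighborhood of $K_O$ in $M$, and let $(P',\Psi')$ represent $\omega$ on $O'$. For $\delta>0$ let $\tilde P=(1-\vartheta(t))P'+\vartheta(t)P$, where $\vartheta$ increases from $0$ to $1$ within $]-\delta,-\delta/2[$. By Lemma \ref{l:reg},
\[
\Psi=\cU_{\tilde P}(0,-\delta)\,\cU_{P'}(-\delta,0)\Psi'\in\cD(P).
\]
Since $\tilde P=P'$ on $O'$, Lemma \ref{l:speed} shows that for small $\delta$ the vectors $\Psi$ and $\Psi'$ define the same state on $\cA(B_O)$. We conclude by Prop. \ref{p:local} (2).
\end{proof}

\subsection{The microlocal spectrum condition}

\begin{proof}[Proof of Thm. \ref{th:main}]
Existence, independence of the chart and property (1) are Thm. \ref{th:exist} and Prop. \ref{p:indep}. Let $\omega$ be a Hadamard state and
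\[
Y=(z_1,k_1;\dots;z_n,k_n)\in\WF(\omega_{l_1\dots l_n}).
\]
Let $O$ be a relatively compact neighborhood of the points $z_i$. We apply Thm. \ref{th:wf} to a pair representing $\omega$ on $O$, with $q_i=Q_{l_i}$ on $O$ and with $I$ containing the times of the $z_i$. This gives $Y\in\Gamma_n(\Lambda)$ for some $\Lambda$.

If the holonomy is nontrivial, (2) follows from Lemma \ref{l:cone} (1). If it is trivial, we use a chart in which $\Omega$ is constant, so that the leading coefficient $V_p\Omega^2$ of $P_M$ is constant. Let $O'$ be as in Lemma \ref{l:ext}. We extend the lower coefficients of $P_M$ from $O'$ by compactly supported functions. On the circle we take $P_p=V_p\Omega^2$. On the line we take $P_p=V_p\Omega^2\varrho_1(x/L)$ with $L$ large, where $\varrho_1>0$ is smooth, equal to $1$ near $0$ and to $\varrho$ near infinity. The resulting interaction is admissible and equals $P_M$ on $O'$, and $d\log P_p$ is zero, resp. $O(1/L)$. By Lemma \ref{l:ext} and Thm. \ref{th:wf}, applied with $I$ fixed, $Y$ satisfies \eqref{e:cone} for values of $\Lambda$ arbitrarily close to $1$. Hence $Y\in\Gamma_n(1)$, and (2) follows from Lemma \ref{l:cone} (2).

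If all the $z_i$ coincide, we keep $P$ fixed and let $|I|\to0$ in Thm. \ref{th:wf}. Again $Y\in\Gamma_n(1)$, which is (3).

Finally, suppose that the $z_i$ are pairwise causally disjoint. Near $(z_1,\dots,z_n)$ the fields commute, so any one of them can be moved to the first or to the last position. Then \eqref{e:cone} gives both $k_i^\pm\ge0$ and $k_i^\pm\le0$. Thus all the $k_i$ vanish, which is impossible. This proves (4).
\end{proof}

\appendix
\section{}\label{app}
\subsection{Proof of Lemma \ref{l:ward}}
We write $\epsilon_k=(1+k^2)^{1/2}$ and $\langle k\rangle=1+|k|$, with $k\in\rr$ or $k\in\zz$.

\subsubsection{Bounds}
Expanding in creation and annihilation operators, we find that $L_X$ is the sum of a term $d\Gamma(\ell)$, a pair creation term and its adjoint. The kernel of $\ell$ is $O((\epsilon_k\epsilon_{k'})^{1/2}\langle k-k'\rangle^{-N})$ for all $N$. By Schur's test, $\pm\ell\le C\epsilon$ and $\ell^2\le C^2\epsilon^2$. Hence $\pm d\Gamma(\ell)\le CH_0$ and, expanding the square in each $n$-particle space, $d\Gamma(\ell)^2\le C^2H_0^2$.

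The kernel of the pair creation term is a linear combination of
\[
\widehat{X^0}(k+k')\frac{\epsilon_k\epsilon_{k'}+kk'-1}{(\epsilon_k\epsilon_{k'})^{1/2}}\quad\hbox{and}\quad\widehat{X^1}(k+k')\frac{k\epsilon_{k'}+k'\epsilon_k}{(\epsilon_k\epsilon_{k'})^{1/2}}.
\]
With $k=\sinh\theta$ and $k'=\sinh\theta'$, the numerators are $\cosh(\theta+\theta')-1$ and $\sinh(\theta+\theta')$. Since $2|\sinh\frac{\theta+\theta'}2|\le|k+k'|$, both are $O(\langle k+k'\rangle^2)$. So the kernel is square integrable. The pair terms are then bounded relative to the number operator, as forms and as operators, and hence relative to $H_0$.

All constants are controlled by finitely many seminorms of $X^0$ and $X^1$. Since $H_0\in\cB$, the first claim follows.

\subsubsection{Commutators}
By \eqref{e:X}, $\p_tX^0=\p_xX^1$ and $\p_tX^1=\p_xX^0$. Commutation with $H_0$ preserves Wick ordering, so the conservation laws of the free energy and momentum densities give
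\begin{equation}\label{e:a1}
\p_tL_X+\i[H_0,L_X]=W(\p_xX^1\lambda^2).
\end{equation}
For the same reason,
\begin{equation}\label{e:a2}
\i[H_0,W(X^0P)]=\int X^0\,\wick{\p_\lambda P(\phi)\,\pi}\,dx.
\end{equation}
Here and below, Wick monomials at a point are understood as forms on $\cD_0$, with matrix elements which are smooth in $x$.

Next, $\i[L_X,\phi]=\beta$, where $\beta=X^0\pi+X^1\p_x\phi$. By Wick's theorem, with $\beta_\delta=j_\delta*\beta$,
\[
\i[L_X,W_\delta(P)]=\int\wick{\p_\lambda P(\phi_\delta)\,\beta_\delta}\,dx+\frac12W_\delta(c_\delta\,\p_\lambda^2P),
\]
where $c_\delta$ is the vacuum expectation of $\phi_\delta\beta_\delta+\beta_\delta\phi_\delta$. The term containing $\pi$ does not contribute to it, and $C_\Sigma'$ is odd. Hence
\[
c_\delta(x)=\iint j_\delta(x-y)j_\delta(x-y')\big(X^1(y)-X^1(y')\big)C_\Sigma'(y-y')\,dy\,dy'.
\]
By \eqref{e:cov}, $c_\delta\to-\frac1{2\pi}\p_xX^1$ uniformly. Since $W_\delta(P)\Psi\to W(P)\Psi$ for $\Psi\in\cD_0$, we can let $\delta\to0$. After an integration by parts in the term containing $\p_x\phi$, we obtain
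\begin{equation}\label{e:a3}
\i[L_X,W(P)]=\int X^0\,\wick{\p_\lambda P(\phi)\,\pi}\,dx-W\Big(\p_x(X^1P)+\frac{\p_xX^1}{4\pi}\p_\lambda^2P\Big).
\end{equation}
The multiplication operators $W(P)$ and $W(X^0P)$ commute. Adding \eqref{e:a1}, \eqref{e:a2} and $W(\p_t(X^0P))$, and subtracting \eqref{e:a3}, we get
\[
\p_tA_X+\i[H,A_X]=W\Big(\delta_XP-\frac{\p_xX^1}{4\pi}\Big).
\]
This is \eqref{e:ward}, because $\int_\Sigma\p_xX^1dx=0$. \qed

\end{document}
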